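\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,fullpage,hyperref}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\E{\mathbb{E}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\den}{den}

\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title[Variable discrete parabolas]{Discrete maximal functions along variable parabolas: $\ell^p$ bounds for $p>1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The maximal function along the discrete parabolas $(y,v(x)y^2)$ is shown to be bounded on $\ell^p(\Z^2)$ for every $p>1$, uniformly over all integer-valued functions $v$ of the first variable. This solves a problem raised by Krause and Roos. For the associated Hilbert transform, truncated at height $N$, we obtain $\ell^p$ bounds that grow like a power of $\log\log N$.
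\end{abstract}

\maketitle

\section{Introduction}

Let $v:\Z\to\Z$ be an arbitrary function, and set
\begin{equation}\label{eqn:M}
\mathcal M_vf(x,z)=\sup_{N\ge1}\frac1N\sum_{y=1}^N|f(x-y,z-v(x)y^2)|,\qquad (x,z)\in\Z^2 .
\end{equation}
Krause and Roos \cite[\S1.1]{KR2} proposed the study of this operator. As far as we know, no bound independent of $v$ was available for any finite $p$.

\begin{mthm}\label{thm:main}
For every $p\in(1,\infty]$ there is a constant $C_p$ such that, for all $v:\Z\to\Z$,
\[ \|\mathcal M_vf\|_{\ell^p(\Z^2)}\le C_p\|f\|_{\ell^p(\Z^2)} . \]
\end{mthm}

The case $v\equiv1$ already contains Bourgain's maximal theorem along the squares. One cannot let $v$ depend on both variables: if $v(1,z)=z$ and $f=\one_{\{(0,0)\}}$, then the maximal function is at least $1$ at every point $(1,z)$.

Krause and Roos also asked for $\ell^p$ bounds, $p\neq2$, for the corresponding singular integral. Here we obtain only a partial result. Let
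\[ \mathcal H_{v,N}f(x,z)=\sum_{0<|y|\le N}\frac{f(x-y,z-v(x)y^2)}{y}. \]

\begin{mthm}\label{thm:hilbert}
For every $p\in(1,\infty)$, every $v:\Z\to\Z$ and every $N\ge100$,
\[ \|\mathcal H_{v,N}f\|_{\ell^p(\Z^2)}\le C_p(\log\log N)^6\|f\|_{\ell^p(\Z^2)} . \]
\end{mthm}

Interpolating the $\ell^2$ bound from \cite{Kra} with the trivial bound gives $(\log N)^{|1-2/p|}$. We do not know whether the remaining loss can be removed.

\subsection{Historical remarks and related problems}
Maximal functions along fixed polynomial curves in $\Z^n$ originate in Bourgain's work on pointwise ergodic theorems \cite{Bou89}. Singular integral versions were treated by Stein and Wainger \cite{SW99} and by Ionescu and Wainger \cite{IW06}, and variational refinements by Mirek, Stein and Trojan \cite{MST}. On $\R^2$, Guo, Hickman, Lie and Roos \cite{GHLR} proved $L^p$ bounds, $1<p<\infty$, for the maximal function and the Hilbert transform along $(t,u(x)t^2)$ with $u$ measurable. See \cite{Wan} for other polynomial curves.

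In the discrete setting, variable curves have been reached through the Fourier transform in $z$. This turns the Hilbert transform into a maximally modulated singular integral of the type studied in \cite{KL17,KR1,KR2,Kra}, and yields its $\ell^2$ boundedness. For \eqref{eqn:M} this route is closed even when $p=2$, because the optimal $N$ depends on $z$. The proof in \cite{GHLR} uses one Littlewood--Paley decomposition in $z$ for all $x$. That is not available either, since the major arcs $\{\xi: v(x)\xi\approx a/q\}$ change arbitrarily with $x$.

At large scales our averages factor into an ordinary average in $x$, an arithmetic operator modulo $Q$, and an ordinary average in $z$. The part of the arithmetic operator that comes from large denominators has small $\ell^2$ norm. However, it is not positive and does not commute with the averages in $x$, so this does not control the supremum. The main new step, Proposition \ref{prop:finite}, shows that it is also small on sequences of bounded $3$-variation. We order the jump times along each line and compare two rows at a time. This leads to a bilinear average along the corner $(w^2,(w+h)^2)$ modulo $Q$.

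For prime moduli, bilinear estimates of this kind are due to Han, Lacey and Yang \cite{HLY}, following Bourgain and Chang \cite{BC}; see also \cite{Lim}. We need highly composite moduli and give an elementary proof. The remaining tools are adapted from earlier work. The use of shifted maximal functions follows \cite{GHLR}. The separation of small and large scales, and the two-parameter Rademacher--Menshov argument, follow \cite{MT16,KMT}.

Since Theorem \ref{thm:main} is uniform in $v$, it extends to arbitrary abelian groups.

\begin{mcor}\label{cor:group}
Let an abelian group $G$ act on a $\sigma$-finite measure space $Y$ by measure preserving maps $S_g$, and let $v:\Z\to G$ be arbitrary. For $p>1$, the operator
\[ f\longmapsto\sup_{N\ge1}\frac1N\sum_{y=1}^N|f(x-y,S_{y^2v(x)}z)| \]
has norm at most $C_p$ on $L^p(\Z\times Y)$.
\end{mcor}

\begin{proof}
We may restrict to finitely many $x$ and $N$, and hence take $G=\Z^m$. Calder\'on's transference principle \cite{Cal} reduces matters to translations on $Y=\Z^m$ and finitely supported $f$. A homomorphism $\Z^m\to\Z$ that is injective on a large box then reduces the claim to Theorem \ref{thm:main}.
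\end{proof}

Take $G=Y=\R^m$ and pass to the limit in Riemann sums. This gives the maximal inequality of \cite{GHLR} along $(t,u(x)t^2)$ for every measurable $u:\R\to\R^m$, with a constant independent of $m$. We do not treat curves of higher degree; the argument in \S\ref{sec:bilinear} depends on factoring a difference of two squares.

\section{Preliminaries}

\subsection{Notation}
Let $e(t)=e^{2\pi it}$ and $\omega(s)=(1+|s|)^{-2}$. We write $[Q]=\{0,\dots,Q-1\}$ and identify this set with $\Z_Q=\Z/Q\Z$. The symbol $\E$ denotes an average over a finite set, or over a period. Finite sets carry normalized counting measure and $\Z$ carries counting measure. The least common denominator of a tuple of rationals is denoted by $\den$. The letters $c,C$ denote positive constants that may change from line to line. They are absolute unless they carry a subscript $p$. Implicit constants may depend on the Lebesgue exponents and on fixed bump functions, but never on $v$.

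The value of our operators in row $x$ involves only $v(x)$, and rows with $v(x)=0$ are covered by classical results. We therefore assume that $v$ never vanishes. For a bounded $1$-periodic function $m$, let $m(D_1)$ be the Fourier multiplier in $x$. Let $m(vD_2)$ be the operator that acts in row $x$ as the multiplier $m(v(x)\xi)$ in $z$. Each coset of $v(x)\Z$ is a copy of $\Z$, so $\ell^p(\Z)$ bounds for multipliers and maximal operators carry over to such operators.

Fix a Schwartz function $\rho$ with $\widehat\rho=1$ on $[-1,1]$ and $\widehat\rho=0$ outside $[-2,2]$. For a smooth $\phi$ supported in $[-1,1]$, put $\phi_j(y)=2^{-j}\phi(2^{-j}y)$ and
\[ T_jf(x,z)=\sum_y\phi_j(y)f(x-y,z-v(x)y^2),\qquad T_j^\lambda g(x)=\sum_y\phi_j(y)e(-\lambda y^2)g(x-y). \]
The $T_j$ are uniformly bounded on every $\ell^p$, because $f\mapsto f(x-y,z-v(x)n)$ is an isometry for fixed $y,n$. Taking Fourier transforms in $z$ gives
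\begin{equation}\label{eqn:plancherel}
(m(vD_2)T_jf)^\wedge(x,\xi)=m(\lambda)\,T_j^\lambda[\widehat f(\cdot,\xi)](x),\qquad\lambda=v(x)\xi .
\end{equation}

\subsection{Exponential sum estimates}
For rational $\alpha,\beta$ we have the standard facts
\begin{equation}\label{eqn:gauss}
|\E_we(\alpha w^2+\beta w)|^2\le\frac2{\den(\alpha)},\qquad \E_we(\alpha w^2+\beta w)=0\ \text{ unless }\den(\alpha)\beta\in\Z .
\end{equation}
For an integer $h\ne0$ they imply
\begin{equation}\label{eqn:gauss2}
|\E_we(\theta w^2-\theta'(w+h)^2)|\le2|h|^{1/2}\den(\theta,\theta')^{-1/2}.
\end{equation}
Indeed, if the average is nonzero and $q=\den(\theta-\theta')$, then $2hq\theta'$ and $2hq\theta$ are integers.

\begin{lem}\label{lem:improving}
Let $p_0=16/9$ and $h\neq0$. Uniformly in $Q$, for functions on $\Z_Q$ and $\Z_Q^2$ respectively,
\begin{gather}
\|\E_wg(\cdot-w^2)\|_2\lesssim\|g\|_{p_0},\label{eqn:imp1}\\
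|\E_{n,n',w}\,g(n-w^2,n')g'(n,n'-(w+h)^2)|\lesssim|h|^{1/2}\|g\|_{p_0}\|g'\|_{p_0}.\label{eqn:imp2}
\end{gather}
\end{lem}

\begin{proof}
There are at most $d^2$ pairs $(\theta,\theta')$ modulo $1$ with denominator $d$. So the averages in \eqref{eqn:gauss2} have $\ell^8$ norm $O(|h|^{1/2})$ in $(\theta,\theta')$. Expand in Fourier series and apply the H\"older and Hausdorff--Young inequalities to get \eqref{eqn:imp2}. The same argument with \eqref{eqn:gauss} gives \eqref{eqn:imp1}.
\end{proof}

Let $N$ be a fixed integer polynomial in three variables of degree at least two. The complete sums $\E\,e(aN/q)$ with $(a,q)=1$ are $O(q^{-c})$ by \cite[Prop.~3]{SW99}. Detecting divisibility with additive characters and using the divisor bound, we obtain
\begin{equation}\label{eqn:congr}
\E_{r\in\Z_q^3}\one_{q\mid N(r)}\lesssim q^{-c}.
\end{equation}

Let $\mathfrak M_j(R)$ be the set of $\lambda$ with $|\lambda-a/q|\le R4^{-j}$ for some $a\in\Z$ and $1\le q\le R$. The next lemma is a single scale form of the $TT^*$ arguments in \cite{SW01,KR1,Kra}.

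\begin{lem}\label{lem:minor}
For $j,R\ge1$ we have $\|\sup_{\lambda\notin\mathfrak M_j(R)}|T_j^\lambda g|\|_{\ell^2}\lesssim R^{-c}\|g\|_{\ell^2}$.
\end{lem}

\begin{proof}
Put $N=2^j$. We may assume that $R$ is large, and that $R<N$, since otherwise $\mathfrak M_j(R)=\R$ by Dirichlet's theorem. Let $\delta$ be a small power of $1/R$. Linearize the supremum by a function $\lambda(x)$ and call the resulting operator $T$. The kernel of $TT^*$ at $(x,x-h)$ is
\[ \sum_y\phi_j(y+h)\overline{\phi_j(y)}\,e\big(\lambda(x-h)y^2-\lambda(x)(y+h)^2\big). \]
It is $O(1/N)$ and vanishes for $|h|>2N$. The linear coefficient of the phase is $-2h\lambda(x)$. If the kernel has modulus at least $\delta/N$, then summation by parts and Weyl's inequality \cite[Prop.~4.3]{GT} give $q\le\delta^{-C}$ with $\|2qh\lambda(x)\|_{\R/\Z}\le\delta^{-C}/N$.

Suppose that this happens for at least $\delta N$ values of $h$. Pigeonhole in $q$ and apply Vinogradov's lemma \cite[Lemma 3.2]{GT}. We get $q'\le\delta^{-C'}$ with $\|q'\lambda(x)\|_{\R/\Z}\le\delta^{-C'}/N^2$. This contradicts $\lambda(x)\notin\mathfrak M_j(R)$ once $\delta^{-C'}\le R$. So the Hermitian kernel has absolute row sums $O(\delta)$, and Schur's test applies.
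\end{proof}

\subsection{Real-variable estimates}
For a sequence $(F_j)$, let $V(F_j)$ be the sum of $\sup_j|F_j|$ and the $3$-variation $\sup_{j_0<j_1<\cdots}(\sum_i|F_{j_{i+1}}-F_{j_i}|^3)^{1/3}$.

\begin{lem}\label{lem:real}
Let $1<p<\infty$, $L>0$, $\sigma\in\R$ and $W\ge1$.

(i) The shifted maximal operator
\[ g\longmapsto\sup_{j:\,2^jL\ge1}\frac1{2^jL}\sum_y\omega\Big(\frac y{2^jL}-\sigma\Big)|g(\cdot-y)| \]
has norm $O(\log(2+|\sigma|))$ on $\ell^p(\Z)$.

(ii) Put $m_{j,\sigma}(\eta)=\widehat\rho(2^jL\eta)e(-2^jL\sigma\eta)$. For finitely supported $\epsilon_j$ with $|\epsilon_j|\le1$, the sums $\sum_j\epsilon_j(m_{j,\sigma}-m_{j,0})$ and $\sum_j\epsilon_j(m_{j,\sigma}-m_{j-1,\sigma})$ are $L^p(\R)$ multipliers of norm $O(\log(2+|\sigma|))$.

(iii) The operator $g\mapsto\sup|g*(\phi_j\,e(-\mu(\cdot)^2))|$, with supremum over $j,\mu$ satisfying $W/2\le4^j|\mu|\le2W$, has norm $O(W^{-c})$ on $L^2(\R)$.

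(iv) The operator $g\mapsto V\big(\frac1N\sum_{y=1}^Ng(\cdot-y):N\ge1\big)$ is bounded on $\ell^2(\Z)$.
\end{lem}

\begin{proof}
Part (i) is the shifted maximal theorem \cite[Theorem 4.1]{Mus}, applied to step functions after splitting $\omega$ into unit intervals. Part (iii) is \cite[Theorem 1]{SW01}. Part (iv) is due to Bourgain \cite{Bou89}; see also \cite{JKRW}.

For (ii), write $a=2^jL$ and let $K_j$ be the kernel of $m_{j,\sigma}-m_{j,0}$. Then $|\widehat{K_j}(\eta)|\lesssim\min(1,|\sigma a\eta|)\one_{|a\eta|\le2}$, and
\[ \int_{|x|>2|y|}|K_j(x-y)-K_j(x)|\,dx\lesssim\min\big(|y|/a,\ 1,\ (1+|\sigma|)a/|y|\big). \]
Both bounds sum in $j$ to $O(\log(2+|\sigma|))$, so Calder\'on--Zygmund theory handles the first sum. The second sum differs from two sums of this type by a Littlewood--Paley multiplier.
\end{proof}

\subsection{Ionescu--Wainger theory}
We use the theorem of \cite{IW06} in the form given in \cite[Theorem 2.1]{MSZ}. Closure under divisors is immediate from the construction in \cite[\S2.1]{MSZ}.

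\begin{prop}\label{prop:iw}
For $\varrho>0$ and each integer $R\ge2$ there is a set of positive integers that is closed under taking divisors, contains $1,\dots,R$, lies in $[1,\max(R,e^{R^\varrho})]$, and has the following property. Let $\mathscr U_R$ be the set of rationals with denominator in this set. Let $q$ or its dual exponent be an even integer. If $m$ is an $L^q(\R)$ multiplier of norm $A$ supported in $|\eta|\le\frac12e^{-R^{2\varrho}}$, then $\sum_{\theta\in\mathscr U_R}m(\cdot-\theta)$ is an $\ell^q(\Z)$ multiplier of norm $O_{q,\varrho}(A\log R)$.
\end{prop}

\subsection{A Rademacher--Menshov inequality}
We call a finite family of operators $(a_j)$ on $\ell^p$ \emph{$A$-unconditional} if $\|\sum_j\epsilon_ja_j\|\le A$ whenever $|\epsilon_j|\le1$.

\begin{lem}\label{lem:rm}
Let $j$ range over an interval of at most $4J$ integers, where $J\ge2$. Let $(a_j)$ and $(b_j)$ be $A$-unconditional on $\ell^p$, let $B$ be bounded on $\ell^p$, and put $U_j=\sum_{i\le j}a_i$ and $V_j=\sum_{i\le j}b_i$. Then
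\begin{gather*}
\big\|\sup_j|U_jBV_jf|\big\|_p\lesssim(\log J)^2A^2\|B\|\,\|f\|_p,\\
\Big\|\sum_jU_jBb_j\Big\|+\Big\|\sum_ja_jBV_j\Big\|\lesssim(\log J)A^2\|B\| .
\end{gather*}
\end{lem}

\begin{proof}
Let the indices start at $0$, and write $a_I=\sum_{i\in I}a_i$. An initial segment is a union of dyadic intervals of distinct lengths. Hence the supremum is at most
\[ \sum_{s,s'}\Big(\sum_{|I|=2^s,\,|I'|=2^{s'}}|a_IBb_{I'}f|^2\Big)^{1/2}, \]
and we apply Khintchine's inequality in $I$ and in $I'$.

Next, the set $\{i<j\}$ is the disjoint union of the products $I^-\times I^+$ of the two halves of dyadic intervals $I$. For a fixed length, $\sum_Ia_{I^-}Bb_{I^+}$ is the expectation of $(\sum_I\epsilon_Ia_{I^-})B(\sum_I\epsilon_Ib_{I^+})$ over random signs. The diagonal and the set $\{i>j\}$ are handled in the same way.
\end{proof}

\section{Reduction to major arcs}

For $k,l\ge0$, let $Q_k=\operatorname{lcm}(1,\dots,2^k)$, so that $2^k\le Q_k\le3^{2^k}$. Define
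\[ \mathcal J_{k,l}=\{j\ge1:2^lQ_k\le2^{j/10}\},\qquad P_{j,k,l}(\lambda)=\sum_{a\in\Z}\widehat\rho\big(4^j2^{-l}(\lambda-a/Q_k)\big). \]
For $j\in\mathcal J_{k,l}$, the convolution kernel of $P_{j,k,l}$ is
\begin{equation}\label{eqn:Pkernel}
n\longmapsto Q_k\one_{Q_k\mid n}\,2^l4^{-j}\rho(2^l4^{-j}n),
\end{equation}
and it has $\ell^1$ norm $O(1)$. The first proposition disposes of the frequencies that these multipliers miss. It is proved in \S\ref{sec:error}.

\begin{prop}\label{prop:error}
For $p\in(1,\infty)$ there are positive integers $A,k_0$ such that the following hold for $k\ge k_0$.

(i) With $l_k=2Ak+1$,
\[ \Big\|\sup_{4^k\le j<4^{k+1}}|(1-P_{j,k,l_k})(vD_2)T_jf|\Big\|_p\lesssim2^{-c_pk}\|f\|_p . \]

(ii) If $\int\phi=0$, then $\|\sum_{j\in I}T_jf\|_p\lesssim k^5\|f\|_p$ for every interval $I\subset[4^k,4^{k+1})$.
\end{prop}

Interpret $P_{j,k,l}$ as $0$ when $k=-1$ or $l=-1$, and put
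\[ \Delta_{j,k,l}=P_{j,k,l}-P_{j,k-1,l}-P_{j,k,l-1}+P_{j,k-1,l-1}. \]

\begin{prop}\label{prop:main}
For $p\in(1,\infty)$ and $k,l\ge0$,
\[ \Big\|\sup_{j\in\mathcal J_{k,l}}|\Delta_{j,k,l}(vD_2)T_jf|\Big\|_p\lesssim2^{-c_p(k+l)}\|f\|_p . \]
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:hilbert}]
The case $p=\infty$ of Theorem \ref{thm:main} is trivial. Choose $\phi\ge\one_{[0,1/2]}$, so that $\mathcal M_vf\lesssim\sup_{j\ge1}T_j|f|$. After increasing $k_0$, every $j\in[4^k,4^{k+1})$ with $k\ge k_0$ lies in $\mathcal J_{k',l'}$ for all $k'\le k$ and $l'\le l_k$. Moreover
\[ P_{j,k,l_k}=\sum_{k'\le k,\ l'\le l_k}\Delta_{j,k',l'} . \]
Theorem \ref{thm:main} follows by summing Proposition \ref{prop:error}(i) over $k$ and Proposition \ref{prop:main} over $k,l$. The finitely many $j<4^{k_0}$ are estimated one at a time.

For Theorem \ref{thm:hilbert}, choose an odd $\phi$ supported in $\frac14\le|t|\le1$ with $\sum_{j\ge1}\phi_j(y)=1/y$ for $|y|\ge1$. Then $\mathcal H_{v,N}-\sum_{2\le2^j\le N}T_j$ has norm $O(1)$. Now sum Proposition \ref{prop:error}(ii) over $k\lesssim\log\log N$.
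\end{proof}

\section{Main argument}

In this section we prove Proposition \ref{prop:main}. Write $Q=Q_k$ and $W=2^l$. By monotone convergence, we may take $f$ finitely supported and let $j$ range over a finite subset of $\mathcal J_{k,l}$. In particular $QW\le2^{j/10}$. We prove three estimates.

\begin{lem}\label{lem:pos}
For $q\in(1,\infty)$, $\ \|\sup_j|P_{j,k,l}(vD_2)T_jf|\|_q\lesssim(1+l)^2\|f\|_q$.
\end{lem}

\begin{lem}\label{lem:osc}
For $l\ge1$, $\ \|\sup_j|\Delta_{j,k,l}(vD_2)T_jf|\|_2\lesssim2^{-cl}\|f\|_2$.
\end{lem}

\begin{lem}\label{lem:arith}
For $k\ge1$, $\ \|\sup_j|(P_{j,k,l}-P_{j,k-1,l})(vD_2)T_jf|\|_2\lesssim2^{2l-ck}\|f\|_2$.
\end{lem}

Since $\min(2^{-cl},2^{2l-ck})\le2^{-c'(k+l)}$, these lemmas give Proposition \ref{prop:main} for $p=2$. Interpolation with Lemma \ref{lem:pos} then gives it for all $p$.

By \eqref{eqn:Pkernel},
\begin{equation}\label{eqn:kernel}
P_{j,k,l}(vD_2)T_jf(x,z)=\sum_{y,n}\kappa_j(y,n)\,Q\one_{Q\mid n-y^2}\,f(x-y,z-v(x)n),
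\end{equation}
where $\kappa_j(y,n)=8^{-j}\kappa(2^{-j}y,4^{-j}n)$ and $\kappa(t,s)=W\phi(t)\rho(W(s-t^2))$.

\begin{proof}[Proof of Lemma \ref{lem:pos}]
If $|Wt-i|\le1$ and $|i|\le W$, then $|Wt^2-i^2/W|\le3$. Hence
\[ |\kappa(t,s)|\lesssim W\sum_{|i|\le W}\omega(Wt-i)\,\omega(Ws-i^2/W). \]
Substitute $y=r+Qy'$ and $n=r^2+Qn'$ with $r\in[Q]$. Then \eqref{eqn:kernel} is at most a constant times the average over $|i|\le W$ and $r\in[Q]$ of
\[ \sum_{y',n'}\frac{QW}{2^j}\omega\Big(\frac{QWy'}{2^j}-i\Big)\frac{QW}{4^j}\omega\Big(\frac{QWn'}{4^j}-\frac{i^2}W\Big)|f(x-r-Qy',z-v(x)(r^2+Qn'))| . \]
This is dominated, uniformly in $j$, by a composition of three operators. The first is a shifted maximal operator along $Q\Z$ in $x$. The second is an isometry. The third acts in each row as a shifted maximal operator along $Qv(x)\Z$. Apply Lemma \ref{lem:real}(i) twice.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:osc}]
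The function $\Delta_{j,k,l}$ is bounded. It vanishes unless $\lambda=a/Q+\mu$ with $W/2\le4^j|\mu|\le2W$, and for each $\lambda$ this holds for at most two values of $j$. Bound the supremum over $j$ by an $\ell^2$ sum and use \eqref{eqn:plancherel}. It then suffices to show that $g\mapsto\sup|T_j^\lambda g|$, with supremum over all such $(j,\lambda)$, has norm $O(W^{-c})$ on $\ell^2(\Z)$.

Put $K(y)=\phi_j(y)e(-\mu y^2)$, so that $|K'|\lesssim W4^{-j}$. For $r\in[Q]$, let $g_r$ be the function on $\R$ that equals $g(x')$ on $[x',x'+Q)$ for each $x'\equiv r\pmod Q$. The factor $e(-ay^2/Q)$ is constant on residue classes. Therefore, for $u\in[x,x+1)$,
\[ |T_j^\lambda g(x)|\le\E_{r\in[Q]}|K*g_r(u)|+O\big(QW2^{-j}M_{HL}g(x)\big), \]
where $M_{HL}$ is the Hardy--Littlewood maximal operator. Since $\E_r\|g_r\|_{L^2}^2=\|g\|_{\ell^2}^2$ and $QW2^{-j}\le W^{-1}$, Lemma \ref{lem:real}(iii) finishes the proof.
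\end{proof}

\subsection{Reduction to a periodic operator}
From now on $k\ge1$, $R=2^{k-1}$ and $Q'=Q_{k-1}$. Let $\Pi$ be the operator that averages a function of $u\in\Z_Q$ over the cosets of $Q'\Z_Q$. Given integers $(v_x)_{x\in[Q]}$ and a function $G$ on $\Z_Q\times\Z$, define functions of $(x,z,u)\in[Q]\times\Z\times\Z_Q$ by
\[ \mathcal AG(x,z,u)=\E_{w,n\in[Q]}\,Q\one_{Q\mid u+n-(x-w)^2}\,G(w,z-v_xn),\qquad\mathcal B=(1-\Pi)\mathcal A . \]
The operator $\mathcal A$ is a positive contraction on $L^2$, with adjoint
\begin{equation}\label{eqn:adjoint}
\mathcal A^*g(w,z)=\E_{x,n\in[Q]}\,g(x,z+v_xn,(x-w)^2-n).
\end{equation}

\begin{prop}\label{prop:finite}
For all $(v_x)$ and every finite sequence $(F_j)$ of functions on $\Z_Q\times\Z$,
\[ \big\|\sup_j|\mathcal BF_j|\big\|_2\lesssim R^{-c}\|V(F_j)\|_2 . \]
\end{prop}

\begin{proof}[Proof of Lemma \ref{lem:arith}, assuming Proposition \ref{prop:finite}]
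The operator in question is \eqref{eqn:kernel} with $Q\one_{Q\mid n-y^2}$ replaced by
\[ \Omega(y,n)=Q\one_{Q\mid n-y^2}-Q'\one_{Q'\mid n-y^2}. \]
Write $x=bQ+x_0$ with $x_0\in[Q]$, and fix $u\in[Q]$. Parametrize the sum by
\[ y=x_0-w+Qy',\qquad n=u+n_0+Qn',\qquad w,n_0\in[Q],\quad y',n'\in\Z . \]
We have $|\nabla\kappa(t,s)|\lesssim W^2\omega(s)\one_{|t|\le1}$. So replacing $\kappa_j(y,n)$ by $\kappa_j(Qy',Qn')$ changes the kernel by at most a constant times
\[ QW^22^{-j}\cdot8^{-j}\one_{|y|\le2^{j+1}}\,\omega(4^{-j}n)\,|\Omega(y,n)| . \]
This has $\ell^1$ norm $O(QW^22^{-j})$. The sum of these errors over $j\in\mathcal J_{k,l}$ is $O(1/Q)$, which is acceptable.

Next, write $\kappa(t,s)=\int_{-1}^1\partial_1\kappa(t',s)\one_{[t',1]}(t)\,dt'$, and put
\[ F_{j,t'}(x,z)=Q2^{-j}\sum_{2^jt'\le Qy'\le2^j}f(x-Qy',z). \]
Let $F^b_{j,t'}(w,z)=F_{j,t'}(bQ+w,z)$ for $w\in[Q]$. Let $\mathcal B_b$ be the operator $\mathcal B$ with coefficients $v_{x_0}=v(bQ+x_0)$. The main term equals
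\[ \int_{-1}^1\sum_{n'}Q4^{-j}\,\partial_1\kappa(t',Q4^{-j}n')\ \mathcal B_bF^b_{j,t'}\big(x_0,\,z-v(x)(u+Qn'),\,u\big)\,dt' . \]
The sum over $n'$ is dominated by $W^2$ times the Hardy--Littlewood maximal function of $\sup_j|\mathcal B_bF_{j,t'}^b|$ along $Qv(x)\Z$. Take $\ell^2$ norms in $(x,z)$, take the quadratic mean over $u$, and apply Proposition \ref{prop:finite} for each $b$. This gives the bound
\[ CW^2R^{-c}\sup_{t'}\|V(F_{j,t'})\|_{\ell^2(\Z^2)} . \]
Up to an error of $\ell^2$ norm $O(Q2^{-j}\|f\|_2)$, the function $F_{j,t'}$ is a combination of two one-sided averages of $f$ along $Q\Z$. Their lengths are nondecreasing in $j$, and their coefficients are bounded and independent of $j$. By Lemma \ref{lem:real}(iv), $\|V(F_{j,t'})\|_2\lesssim\|f\|_2$.
\end{proof}

\subsection{Two lemmas on pairs of rows}
The following estimate is proved in \S\ref{sec:bilinear}.

\begin{prop}\label{prop:bilinear}
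Let $h\ne0$, and let $\psi,\psi'$ be functions on $\Z_Q^2$ bounded by $1$. Suppose that the Fourier transform of $\psi$ in the first variable vanishes at all fractions with denominator at most $R$. Then
\[ \E_{n,n'}\big|\E_w\,\psi(n-w^2,n')\,\psi'(n,n'-(w+h)^2)\big|^2\lesssim|h|R^{-c}. \]
\end{prop}

In the next two lemmas $h\ne0$, the functions $g,g'$ on $\Z_Q^2$ are complex-valued, and the functions $t,t'$ on $\Z_Q^2$ are real-valued. We abbreviate
\[ X=(n-w^2,n'),\qquad X'=(n,n'-(w+h)^2). \]
Let $\Pi_1$ and $\Pi_2$ denote $\Pi$ acting in the first and second variable. Every power of two not exceeding $R$ divides $Q$.

\begin{lem}\label{lem:threshold}
Put $\psi_\tau=(1-\Pi_1)(g\one_{t\ge\tau})$ and $\psi'_\tau=(1-\Pi_2)(g'\one_{t'\ge\tau})$. Then
\[ \E_{n,n'}\sup_{\tau\in\R}|\E_w\,\psi_\tau(X)\psi'_\tau(X')|\lesssim|h|R^{-c}\|g\|_2\|g'\|_2 . \]
\end{lem}

\begin{proof}
By \eqref{eqn:imp2}, the left side is $O(|h|^{1/2}\|g\|_{p_0}\|g'\|_{p_0})$. If $\|g\|_2=1$, then $\|g\one_{|g|>\Lambda}\|_{p_0}\le\Lambda^{-1/8}$. Taking $\Lambda$ to be a small power of $R$, we see that it suffices to prove the bound $|h|R^{-c}$ when $|g|,|g'|\le1$.

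Let $L\le R$ be a power of two. For each $n'$, order the points of $\Z_Q\times\{n'\}$ by the value of $t$, and split them into $L$ consecutive groups of equal size. Let $S_i$ be the union over $n'$ of the $i$th groups. Define $S_i'$ in the same way, using $t'$ and the lines $\{n\}\times\Z_Q$.

On each line, the set $\{t\ge\tau\}$ consists of some whole groups and a subset of one further group. The same holds for $t'$. Thus the supremum is at most a constant times
\begin{multline*}
\sum_{i,i'}\big|\E_w\,(1-\Pi_1)(g\one_{S_i})(X)\,(1-\Pi_2)(g'\one_{S'_{i'}})(X')\big|\\
+\max_i\E_w(1+\Pi_1)\one_{S_i}(X)+\max_i\E_w(1+\Pi_2)\one_{S'_i}(X').
\end{multline*}
The operator $1-\Pi_1$ removes every frequency with denominator at most $R$. So Proposition \ref{prop:bilinear} bounds the $L^2$ norm of the first term by $O(L^2|h|^{1/2}R^{-c})$. By \eqref{eqn:imp1} on each line, the squared $L^2$ norm of each maximum is $O(L\cdot L^{-2/p_0})=O(L^{-1/8})$. Take $L$ comparable to a small power of $R$.
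\end{proof}

\begin{lem}\label{lem:collision}
Suppose that for each $(n,n')$ we are given $L$ disjoint intervals, and a map $w\mapsto I(w,n,n')$ that takes each of them as its value for exactly $Q/L$ values of $w$. Then
\[ \E_{n,n',w}\,|g(X)g'(X')|\,\one_{t(X),\,t'(X')\in I(w,n,n')}\lesssim|h|L^{-c}\|g\|_2\|g'\|_2 . \]
\end{lem}

\begin{proof}
By the truncation used in the previous proof, it suffices to treat $g=g'=1$. Let $\nu$ be the sum of the distributions of $t$ and $t'$, a measure on $\R$ of mass $2$. Put $\delta=L^{-1/2}$. For each $(n,n')$, at most $2/\delta$ of the given intervals have $\nu$-measure greater than $\delta$. These intervals contribute at most $2/(\delta L)=2\delta$.

Every interval of $\nu$-measure at most $\delta$ lies in one of the sets
\[ Z_m=\{s:\ \nu(\{s\})\le\delta,\ \ m\delta\le\nu((-\infty,s])\le(m+2)\delta\},\qquad0\le m\le2/\delta . \]
These satisfy $\nu(Z_m)\le3\delta$. By \eqref{eqn:imp2}, the remaining intervals contribute at most
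\[ \sum_m\E_{n,n',w}\one_{t(X)\in Z_m}\one_{t'(X')\in Z_m}\lesssim|h|^{1/2}\delta^{2/p_0-1}=|h|^{1/2}\delta^{1/8}.\qedhere \]
\end{proof}

\subsection{Proof of Proposition \ref{prop:finite}}\

\emph{Step 1: reduction to a single jump.}
Write $V=V(F_j)$, a function of $(w,z)$, and let $0<\delta<1$. At each $(w,z)$, stop whenever $F_j$ has moved by more than $\delta V$ since the previous stop. There are at most $\delta^{-3}$ stops. So $F_j$ is the sum of an error bounded by $\delta V$ and of $O(\delta^{-3})$ terms of the form $a(w,z)\one_{\ell(w,z)\le j}$, where $|a|\le V$ and $\ell$ is integer-valued. The error contributes at most $\|(1+\Pi)\mathcal A(\delta V)\|_2\le2\delta\|V\|_2$. Taking $\delta$ to be a small power of $1/R$, it suffices to prove
\begin{equation}\label{eqn:jump}
\big\|\sup_j|\mathcal B(a\one_{\ell\le j})|\big\|_2\lesssim R^{-c}\|a\|_2 .
\end{equation}
Replace $\ell(w,z)$ by $\ell(w,z)-w/(2Q)$. This does not change the sets $\{\ell\le j\}$, and makes $\ell(\cdot,z)$ injective.

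Linearize the supremum by a function $t(x,z,u)$. For $g\in L^2$ and $\tau\in\R$, set
\[ \mathcal G_\tau=\mathcal A^*(1-\Pi)(g\one_{t\ge\tau}). \]
By duality, \eqref{eqn:jump} follows from
\begin{equation}\label{eqn:dual}
\|\mathcal G_{\ell(w,z)}(w,z)\|_2\lesssim R^{-c}\|g\|_2 .
\end{equation}

\emph{Step 2: ordering the jump times.}
Let $L\le R$ be a power of two. For each $z$, split the $Q$ values of $\ell(\cdot,z)$ into $L$ consecutive groups of equal size. Their convex hulls are disjoint intervals, with left endpoints $\tau_1(z),\dots,\tau_L(z)$. Let $I(w,z)$ be the interval that contains $\ell(w,z)$. Moving the threshold from $\ell(w,z)$ to the left endpoint of $I(w,z)$ affects only the points where $t\in I(w,z)$. Hence
\[ |\mathcal G_{\ell(w,z)}(w,z)|\le\sum_{i=1}^L|\mathcal G_{\tau_i(z)}(w,z)|+\mathcal A^*(1+\Pi)\big(|g|\one_{t\in I(w,z)}\big)(w,z). \]
The term containing $\Pi$ is an average of terms without $\Pi$, in which $g$ and $t$ are translated in $u$. It is therefore enough to prove, for an arbitrary function $\tau(z)$, that
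\begin{align}
\|\mathcal G_{\tau(z)}(w,z)\|_2&\lesssim R^{-c}\|g\|_2,\label{eqn:first}\\
\big\|\mathcal A^*\big(|g|\one_{t\in I(w,z)}\big)(w,z)\big\|_2&\lesssim L^{-c}\|g\|_2 .\label{eqn:second}
\end{align}
Indeed, \eqref{eqn:dual} then follows by taking $L$ comparable to a small power of $R$.

\emph{Step 3: comparing two rows.}
Write $g_x=g(x,\cdot,\cdot)$ and $t_x=t(x,\cdot,\cdot)$. By \eqref{eqn:adjoint}, the functions in \eqref{eqn:first} and \eqref{eqn:second} have the form $\E_xY_x$, where
\[ Y_x(w,z)=\E_{n\in[Q]}\Psi_{x,w,z}(z+v_xn,(x-w)^2-n). \]
Here $\Psi_{x,w,z}$ is $(1-\Pi)(g_x\one_{t_x\ge\tau(z)})$ in the first case and $|g_x|\one_{t_x\in I(w,z)}$ in the second. In both cases $|\Psi_{x,w,z}|\le(1+\Pi)|g_x|$, so $\|Y_x\|_2\le2\|g_x\|_2$.

Let $H\le R$ be a power of two, and split $[Q]$ into blocks of $H$ consecutive integers. By Jensen's inequality,
\begin{equation}\label{eqn:vdc}
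\|\E_xY_x\|_2^2\le\frac4H\|g\|_2^2+\E_{\text{blocks }\mathfrak b}\ \E_{x,x'\in\mathfrak b}\one_{x\ne x'}|\langle Y_x,Y_{x'}\rangle| .
\end{equation}
Fix $x\ne x'$ in one block and put $h=x-x'$, so that $0<|h|<H$. Expand $\langle Y_x,Y_{x'}\rangle$ as a sum over $z$ and an average over $w,n,n'$. Translate $w$ by $x$, and substitute $z=z_0-v_xn-v_{x'}n'$. The two factors are then evaluated at
\[ (z_0-v_{x'}n',\ w^2-n)\qquad\text{and}\qquad(z_0-v_xn,\ (w+h)^2-n'). \]
For fixed $z_0$, define functions on $\Z_Q^2$ by
\[ \tilde g(m,n')=g_x(z_0-v_{x'}n',-m),\qquad\tilde g'(n,m)=\overline{g_{x'}(z_0-v_xn,-m)}, \]
where $n,n'$ are represented in $[Q]$. Define $\tilde t,\tilde t'$ likewise. In these coordinates the two evaluation points are $X$ and $X'$.

In the first case, the threshold $\tau(z)$ depends on $(n,n')$ but not on $w$, so Lemma \ref{lem:threshold} applies. In the second case, the intervals $I(w+x,z)$ satisfy the hypothesis of Lemma \ref{lem:collision}. We also have $\sum_{z_0}\|\tilde g\|_2^2=\|g_x\|_2^2$ and $\sum_{z_0}\|\tilde g'\|_2^2=\|g_{x'}\|_2^2$. Summing over $z_0$ gives
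\[ |\langle Y_x,Y_{x'}\rangle|\lesssim H\varepsilon\|g_x\|_2\|g_{x'}\|_2, \]
with $\varepsilon=R^{-c}$ in the first case and $\varepsilon=L^{-c}$ in the second. Choosing $H$ comparable to $\varepsilon^{-1/2}$ in \eqref{eqn:vdc} proves \eqref{eqn:first} and \eqref{eqn:second}. \qed

\section{A bilinear estimate: Proof of Proposition \ref{prop:bilinear}}\label{sec:bilinear}

The opening step is similar to that in \cite{BC,HLY}. Put
\[ F_s(n,n')=\psi(n-s,n')\overline{\psi(n,n')},\qquad G_t(n,n')=\overline{\psi'(n,n'-t)}\psi'(n,n'). \]
Expand the square and apply Parseval's identity on $\Z_Q^2$. The quantity to be estimated equals $\sum_\xi\Lambda_\xi$, where $\xi$ runs over $(Q^{-1}\Z/\Z)^2$ and
\[ \Lambda_\xi=\E_{w,w'}\,\widehat{F_s}(\xi)\overline{\widehat{G_t}(\xi)}\,e\big(-\xi_1w'^2+\xi_2(w'+h)^2\big), \]
with $s=w^2-w'^2$ and $t=(w+h)^2-(w'+h)^2$. Let $D=R^{1/12}$.

\emph{Case I: $\den(\xi)\le D$.}
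Write $\psi(n,n')=\sum_\theta\gamma_\theta(n')e(\theta n)$. Then
\[ \widehat{F_s}(\xi)=\sum_\theta e(-\theta s)\,\E_{n'}\gamma_\theta(n')\overline{\gamma_{\theta-\xi_1}(n')}e(-\xi_2n'). \]
By the Cauchy--Schwarz inequality, the coefficients of this trigonometric polynomial in $s$ have $\ell^1$ norm at most $1$. They vanish unless $\den(\theta)>R$. Similarly, $\widehat{G_t}(\xi)$ is a trigonometric polynomial in $t$ whose coefficients have $\ell^1$ norm at most $1$. Applying \eqref{eqn:gauss2} to the average over $w$ gives $|\Lambda_\xi|\le2(|h|/R)^{1/2}$. There are at most $D^3$ such $\xi$, so they contribute $O(|h|R^{-1/4})$.

\emph{Case II: $\den(\xi)>D$.}
Choose real representatives for $\xi_1,\xi_2$, and let all variables range over $\Z_M$, where $M=4Q$. Put $a=w-w'$ and $b=w+w'$. Then $s=ab$ and $t=ab+2ha$, and the phase becomes
\[ \alpha(b-a)^2+h\xi_2(b-a)+h^2\xi_2,\qquad\alpha=(\xi_2-\xi_1)/4 . \]
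Averaging over $(w,w')$ amounts to averaging over $(a,b)$ with the weight $1+e((a+b)/2)$. Thus $\Lambda_\xi$ is the sum over $\beta\in\{h\xi_2,h\xi_2+\frac12\}$ of expressions
\begin{equation}\label{eqn:form}
\E_{a,b}\,f(ab)\overline{g(ab+2ha)}\,\zeta(a)\,e(\alpha b^2+\beta b),
\end{equation}
where $f(s)=\widehat{F_s}(\xi)e(-2\alpha s)$, $g(t)=\widehat{G_t}(\xi)$ and $|\zeta|=1$. Put $d=\den(\alpha,\beta)$. Since $2hd\,\xi\in\Z^2$, we have $d\ge D/(2|h|)$.

Replace $a$ by $au$, average over the units $u\in\Z_M^\times$, and substitute $b=u^{-1}s$. Then \eqref{eqn:form} becomes
\begin{equation}\label{eqn:form2}
\frac M{|\Z_M^\times|}\,\E_a\,\E_{s,u\in\Z_M}\,f_a(s)\overline{g_a(s+2hu)}\,K(s,u),
\end{equation}
where $f_a(s)=f(as)$, $g_a(s)=g(as)$ and
\[ K(s,u)=\one_{\Z_M^\times}(u)\,\zeta(au)\,e(\alpha u^{-2}s^2+\beta u^{-1}s). \]
Fix $a$. The Cauchy--Schwarz inequality in the variable $s+2hu$ bounds the squared modulus of the inner average by
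\[ \|g_a\|_2^2\ \E_{s,m}f_a(s)\overline{f_a(s-2hm)}\ \E_uK(s,u)\overline{K(s-2hm,u+m)} . \]
We have $\E_m|f_a(s-2hm)|^2\le2|h|\,\|f_a\|_2^2$. A second application of Cauchy--Schwarz therefore bounds the inner average by $(2|h|\,\Xi)^{1/4}\|f_a\|_2\|g_a\|_2$, where
\[ \Xi=\E_{s,m}\big|\E_uK(s,u)\overline{K(s-2hm,u+m)}\big|^2 . \]
Expanding the square gives
\[ \Xi\le\E_{m,u,u'}\,\one_{u,\,u+m,\,u',\,u'+m\in\Z_M^\times}\,\big|\E_s\,e\big(\alpha X_2s^2+(\beta X_1+\alpha Y)s\big)\big| . \]
Here $Y\in\Z_M$ does not depend on $s$, and
\[ X_r=u^{-r}-(u+m)^{-r}-u'^{-r}+(u'+m)^{-r}. \]
Clearing denominators shows that $X_r$ is a unit times $N_r(m,u,u')$, where $N_1,N_2$ are fixed integer polynomials of degree at least three. For example, $N_1=m(u'-u)(u+u'+m)$.

Let $q=\den(\alpha)$, and suppose first that $q\ge d^{1/2}$. By \eqref{eqn:gauss}, the average over $s$ is at most $(2\gcd(q,N_2)/q)^{1/2}$. By \eqref{eqn:congr} and the divisor bound, $\gcd(q,N_2)\le q^{1/2}$ outside a set of triples of measure $O(q^{-c})$.

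Suppose instead that $q<d^{1/2}$. By \eqref{eqn:gauss}, the average over $s$ vanishes unless $q\beta X_1\in\Z$. Since $\den(q\beta)=d/q>d^{1/2}$, this forces $d/q$ to divide $N_1$. By \eqref{eqn:congr}, that happens on a set of measure $O(d^{-c})$.

In both cases $\Xi\lesssim d^{-c}$. Mertens' estimate gives $M/|\Z_M^\times|\lesssim k$. Returning to \eqref{eqn:form2}, we obtain
\[ |\Lambda_\xi|\lesssim k|h|D^{-c}\big(\E_{a,s}|\widehat{F_{as}}(\xi)|^2\big)^{1/2}\big(\E_{a,s}|\widehat{G_{as}}(\xi)|^2\big)^{1/2}. \]
The functions $F_s$ and $G_t$ are bounded by $1$. By Cauchy--Schwarz and Parseval, the sum over $\xi$ is $O(k|h|D^{-c})$. Since $k\lesssim\log(2R)$, this completes the proof. \qed

\section{Error estimate: Proof of Proposition \ref{prop:error}}\label{sec:error}

Let $A$ be a positive integer, to be chosen in terms of $p$, and let $k$ be large. In this section
\[ J=4^k,\qquad R=J^A,\qquad j_0=J/4,\qquad J\le j<4J . \]
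Let $\Theta=\mathscr U_R$ be the set from Proposition \ref{prop:iw} with $\varrho=1/(4A)$. Then $R$, $Q_k$, the denominators in $\Theta$, and the cardinality of $\Theta/\Z$ are all $2^{o(J)}$. For $|t|\le1$, define
\begin{align*}
U_{j,t}(\lambda)&=\sum_{\theta\in\Theta}\widehat\rho\big(4^jR^{-1}(\lambda-\theta)\big)\,e\big(-4^jt^2(\lambda-\theta)\big),\\
V_{j,t}(\eta)&=\sum_{\theta\in\Theta}\widehat\rho\big(2^jR^{-2}(\eta-\theta)\big)\,e\big(-2^jt(\eta-\theta)\big).
\end{align*}
In each sum the terms have disjoint supports. We use the same letters for the operators $U_{j,t}(vD_2)$ and $V_{j,t}(D_1)$.

The bumps here are those of Lemma \ref{lem:real}(ii), with shifts $|\sigma|\le R^2$. They are narrow enough for Proposition \ref{prop:iw}. Combining the two results and interpolating, we obtain on every $\ell^q$, $1<q<\infty$:
\begin{equation}\label{eqn:uncond}
\begin{gathered}
\|U_{j,t}\|\lesssim k,\text{ and the families }(U_{j,t}-U_{j-1,t})_{J<j<4J}\text{ and }(U_{j,t}-U_{j,0})_j\\
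\text{are $O(k^2)$-unconditional. The same holds for }V_{j,t}.
\end{gathered}
\end{equation}
Let $B$ be the operator $T_{j_0}$ formed with a bump $\chi$ of integral $1$ in place of $\phi$, and put
\[ S_j=\int\phi(t)\,U_{j,t}BV_{j,t}\,dt . \]

\begin{lem}\label{lem:approx}
We have $\|T_j-S_j\|_{\ell^2\to\ell^2}\lesssim R^{-c}$, where $c$ does not depend on $A$.
\end{lem}

\begin{proof}
The multiplier $1-U_{j,0}$ vanishes on $\mathfrak M_j(R)$. By \eqref{eqn:plancherel} and Lemma \ref{lem:minor}, the operator $(1-U_{j,0})T_j$ has norm $O(R^{-c})$.

It remains to compare $U_{j,0}T_j$ with $S_j$. Take the Fourier transform in $z$ and put $\lambda=v(x)\xi$. Both operators vanish unless $\lambda=\theta+\mu$ with $\theta\in\Theta$ and $|\mu|\le2R4^{-j}$. In that case each acts in $x$ as $\widehat\rho(4^j\mu/R)$ times a convolution. The kernel for $U_{j,0}T_j$ is $K(y)=\phi_j(y)e(-\lambda y^2)$. With $a=2^j/R^2$ and $\rho^a=a^{-1}\rho(\cdot/a)$, the kernel for $S_j$ is
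\[ \tilde K(y)=\int\phi(t)e(-4^jt^2\mu)\sum_{y'}\chi_{j_0}(y')e(-\lambda y'^2)\sum_{\beta\in\Theta/\Z}e(\beta(y-y'))\,\rho^a(y-y'-2^jt)\,dt . \]
We make three changes. First drop $y'$ from the argument of $\rho^a$. Then replace $e(-\lambda y'^2)$ by $e(-\theta y'^2)$. Finally, replace the resulting smooth average over $y'$ by the complete average. The relative errors are $2^{o(J)}$ times $2^{j_0-j}$, $4^{j_0-j}$ and $2^{-j_0}$ respectively. Hence, up to $O(2^{-J/5}\,2^{-j}\omega(2^{-j}y))$,
\[ \tilde K(y)=\Big[\sum_{\beta\in\Theta/\Z}e(\beta y)\,\E_we(-\theta w^2-\beta w)\Big]\int\phi_j(s)e(-\mu s^2)\rho^a(y-s)\,ds . \]
Let $q=\den(\theta)$. By \eqref{eqn:gauss}, only $\beta\in q^{-1}\Z$ contribute to the bracket. All such $\beta$ lie in $\Theta$, because its set of denominators is closed under divisors. So the bracket equals $e(-\theta y^2)$.

The function $\phi_j(s)e(-\mu s^2)$ has derivative $O(R4^{-j})$. So the integral equals $\phi_j(y)e(-\mu y^2)+O(R^{-1}2^{-j}\omega(2^{-j}y))$. We conclude that $|K(y)-\tilde K(y)|\lesssim R^{-1}2^{-j}\omega(2^{-j}y)$, uniformly in $\lambda$. Young's inequality and Plancherel's theorem finish the proof.
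\end{proof}

By \eqref{eqn:uncond}, the operator $T_j-S_j$ has norm $O(k^2)$ on every $\ell^q$. Interpolation gives $\|T_j-S_j\|_{\ell^p\to\ell^p}\lesssim k^2R^{-c_p}$. We now fix $A$ so large that this is $O(J^{-2})$. After summation in $j$ these errors are $O(J^{-1})$. So it suffices to prove both parts of Proposition \ref{prop:error} with $S_j$ in place of $T_j$.

For part (i), put $P_*=P_{j_0,k,k}$, and note that $2^{l_k}=2R$. We claim that
\begin{equation}\label{eqn:swap}
(1-P_{j,k,l_k})U_{j,t}=U_{j,t}(1-P_*).
\end{equation}
Let $\lambda=\theta+\mu$ lie in the support of $U_{j,t}$. If $\theta\in Q_k^{-1}\Z$, then $P_{j,k,l_k}(\lambda)=P_*(\lambda)=1$. Otherwise $\lambda$ has distance at least $2^{-o(J)}$ from $Q_k^{-1}\Z$, and both multipliers vanish at $\lambda$. This proves \eqref{eqn:swap}.

Since $P_*=1$ on $\mathfrak M_{j_0}(2^k)$, Lemma \ref{lem:minor} shows that $B'=(1-P_*)(vD_2)B$ has norm $O(2^{-ck})$ on $\ell^2$. It is uniformly bounded on every $\ell^q$, so it has norm $O(2^{-c_pk})$ on $\ell^p$. By \eqref{eqn:swap},
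\[ (1-P_{j,k,l_k})(vD_2)S_j=\int\phi(t)\,U_{j,t}B'V_{j,t}\,dt . \]
Lemma \ref{lem:rm} and \eqref{eqn:uncond} now bound the maximal operator by $O(k^62^{-c_pk})$, which gives (i).

For part (ii), the condition $\int\phi=0$ allows us to write
\[ S_j=\int\phi(t)\big[(U_{j,t}-U_{j,0})BV_{j,t}+U_{j,0}B(V_{j,t}-V_{j,0})\big]\,dt . \]
The second inequality of Lemma \ref{lem:rm}, together with \eqref{eqn:uncond}, gives $\|\sum_{j\in I}S_j\|_{\ell^p\to\ell^p}\lesssim k^5$. \qed

\end{document}
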